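\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Two-phase parabolic Bernoulli problems]{Regularity of flat free boundaries in two-phase parabolic problems of Bernoulli type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that flat free boundaries of the two-phase parabolic Bernoulli problem with forcing terms satisfy Schauder estimates of every order, regardless of the degeneracy of the negative phase. As a consequence, we characterize the regular points of all limits of the two-phase flame propagation model of Caffarelli, Lederman and Wolanski.
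\end{abstract}

\maketitle

\section{Introduction}

Let $H=\p_t-\Delta$ be the heat operator in $\R^{n+1}$, $n\ge2$. For $X_0=(x_0,t_0)$ let $Q_r(X_0)=B_r(x_0)\times(t_0-r^2,t_0]$, and let $Q_r=Q_r(0)$. Given bounded functions $f_\pm$ in $Q_1$, we study the problem
\begin{equation}\label{fb}
\begin{cases}
Hu=f_+ & \text{in } \Omega^+(u):=\{u>0\},\\
Hu=f_- & \text{in } \Omega^-(u):=\{u\le0\}^\circ,\\
u_\nu^+=G(u_\nu^-) & \text{on } F(u):=\p\Omega^+(u).
\end{cases}
\end{equation}
Interior and boundary are relative to $Q_1$, and $u^\pm_\nu$ is the derivative of $u^\pm$ along the spatial normal pointing into $\Omega^\pm(u)$. We assume that
\[
G\in C^\infty([0,\infty)),\qquad G'\ge0,\qquad G(0)>0 .
\]

The main example is $G(b)=\sqrt{1+b^2}$. It comes from the theory of premixed flames, as the high activation energy limit $\eps\to0$ of
\begin{equation}\label{sp}
\Delta u^\eps-\p_tu^\eps=\omega_\eps(u^\eps),\qquad \omega_\eps(s)=\eps^{-1}\omega(s/\eps).
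\end{equation}
Here $\omega$ is Lipschitz, positive in $(0,1)$ and zero elsewhere, with $\int\omega=1/2$. See \cite{CV} for nonnegative solutions and \cite{CLW1,CLW2} for solutions which change sign.

Our main theorem concerns viscosity solutions (Definition \ref{visc}). We write $C^{k,\gamma}$ for the parabolic H\"older class $C^{k+\gamma,(k+\gamma)/2}$. A constant is universal if it depends only on $n,k,\gamma,L$ and $G$.

\begin{thm}\label{main}
Let $k\ge1$, $0<\gamma<1$, and let $u$ be a viscosity solution of \eqref{fb} in $Q_1$ with $|u|,|f_\pm|\le L$. If $k\ge2$, assume also that $\|f_\pm\|_{C^{k-2,\gamma}(Q_1)}\le L$. There is a universal $\bar\eta>0$ with the following property. If
\begin{equation}\label{flat}
Q_1\cap\{x_n>\eta\}\subset\Omega^+(u),\qquad Q_1\cap\{x_n<-\eta\}\subset\Omega^-(u)
\end{equation}
for some $0<\eta\le\bar\eta$, then in $Q_{1/2}$ the free boundary is a $C^{k,\gamma}$ graph $x_n=\varphi(x',t)$, the solution is $C^{k,\gamma}$ up to it from both sides, and the free boundary condition holds pointwise. All the norms are bounded by a universal constant.
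\end{thm}

Neither Lipschitz continuity nor nondegeneracy of $u$ is assumed. The slope $u^-_\nu$ may vanish on part of the free boundary.

\begin{cor}\label{smooth}
Let $u$ satisfy the hypotheses of Theorem \ref{main} with $k=1$, $\gamma=1/2$. If $f_\pm\in C^\infty$, then in $Q_{1/2}$ the free boundary is $C^\infty$ in space and time, and $u$ is $C^\infty$ up to it from both sides.
\end{cor}

We apply these results to \eqref{sp}. A \emph{limit solution} in an open set $\mathcal U\subset\R^{n+1}$ is a locally uniform limit of classical solutions of \eqref{sp} along a sequence $\eps\to0$. Set
\[
u_{X_0,r}(x,t)=r^{-1}u(x_0+rx,t_0+r^2t).
\]
A \emph{blow-up} at $X_0$ is a locally uniform limit of $u_{X_0,r_j}$ with $r_j\to0$. We call $X_0\in F(u)$ \emph{regular} if, in a full space-time neighborhood of $X_0$, $F(u)$ is a $C^\infty$ graph in a spatial direction which separates $\Omega^+(u)$ from $\Omega^-(u)$, $u$ is $C^\infty$ up to it from both sides, and $(u_\nu^+)^2-(u_\nu^-)^2=1$.

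\begin{thm}\label{limit}
Let $u$ be any limit solution.
\begin{enumerate}
\item[(i)] A point $X_0\in F(u)$ is regular if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $\limsup_{r\to0}\,r^{-1}\sup_{Q_r(X_0)}u^->0$;
\item[(b)] the restriction to $\{t<0\}$ of some blow-up at $X_0$ vanishes in a half-space $\{x\cdot e<0\}$, but not identically.
\end{enumerate}
\item[(ii)] Outside a set of parabolic Hausdorff dimension at most $n$, every point of $F(u)$ is regular or has a blow-up equal to $c|x\cdot e|$ for $t<0$, with $c\ge0$ and $|e|=1$.
\end{enumerate}
\end{thm}

A smooth free boundary has parabolic dimension $n+1$. The second alternative in (ii) cannot be removed, because $c|x_n|$ is itself a limit solution for $0<c<1$.

Let us compare these statements with what is known. In the elliptic case, the regularity of flat two-phase free boundaries is due to Caffarelli \cite{C1}, and to De Silva, Ferrari and Salsa \cite{DFS1,DFS2} when forcing terms are present. The stationary version of criterion (a) was obtained by Lederman and Wolanski \cite{LW}.

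In the parabolic case, Caffarelli, Lederman and Wolanski \cite{CLW1,CLW2} proved that, under additional hypotheses, limit solutions satisfy the free boundary condition in a pointwise or viscosity sense. The regularity of the free boundary was left open. Fornari \cite{F} and Backing \cite{B} treated free boundaries which are assumed to be Lipschitz graphs, under a nondegeneracy condition. The closest result to ours is that of Andersson and Weiss \cite{AW}. For \emph{nonnegative} solutions in the sense of domain variations, with no forcing term, they showed that one-sided flatness implies H\"older continuity of the spatial normal. They also pointed to two-phase problems as a possible further application. To our knowledge, no flatness theorem was available for \eqref{fb}, even when $f_\pm=0$ and both phases are nondegenerate. Flatness theorems for other two-phase parabolic problems can be found in \cite{ACS}, where the velocity enters the free boundary condition, and in \cite{KS,CMST}, where the spatial gradient does not jump.

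Our proof builds on the key idea of \cite{DFS2}. There, the solution is approximated by two-phase polynomials which solve the problem to high order at a point. When the negative phase degenerates, it is approximated additively by a polynomial with no prescribed sign. A one-sided boundary estimate then turns this approximation into information on $u^+_\nu$ at points where the free boundary is touched by a smooth surface. In \cite{DFS2} this mechanism is used in the degenerate branch of a dichotomy. We use it at every scale and for both phases, so that a single iteration covers all slopes and all orders $k$.

Section \ref{strategy} contains the definitions and a sketch of the argument. Theorem \ref{main} is proved in Sections \ref{initial}--\ref{iteration}, and Theorem \ref{limit} in Section \ref{singular}. Appendix A gives the boundary estimate, and Appendix B collects the facts about \eqref{sp} that we need.

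\section{Outline and strategy}\label{strategy}

We write $X=(x,t)$, $X'=(x',t)$ and $\|X\|=|x|+|t|^{1/2}$. The symbol $\nabla$ denotes the spatial gradient. We fix a smooth extension of $G$ to $\R$, which need not be monotone. The following is a parabolic form of the definition in \cite{DFS1}.

\begin{defn}\label{visc}
A function $u\in C(Q_1)$ is a viscosity solution of \eqref{fb} if $Hu=f_\pm$ in $\Omega^\pm(u)$ in the sense of distributions, and the following holds. Let $X_0\in F(u)$, let $D$ be smooth near $X_0$ with $D(X_0)=0$ and $\nabla D(X_0)\neq0$, and let $A>0$, $B\ge0$. If
\[
u\ge AD^+-BD^-\quad(\text{resp. }\le)\quad\text{in some }Q_r(X_0),
\]
then $A|\nabla D(X_0)|\le G(B|\nabla D(X_0)|)$ (resp. $\ge$).
\end{defn}

Taking $B=0$ and $A$ small, we see that $Q_r(X_0)$ meets $\Omega^+(u)$ whenever $X_0\in F(u)$. Thus no free boundary points are lost when $u$ is restricted to a subcylinder. The function $u_{X_0,r}$ is a solution with the same $G$ and with forcing terms $rf_\pm(x_0+rx,t_0+r^2t)$. By Kato's inequality, applied to $(\pm u-s)^+$ with $s\downarrow0$,
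\begin{equation}\label{kato}
Hu^\pm\le\|f_\pm\|_\infty\quad\text{in }Q_1 .
\end{equation}

Degrees of polynomials are parabolic, that is, $t$ counts twice. We denote by $T_m$ the Taylor polynomial of degree $m$ at the origin, with $T_{-1}=0$.

A \emph{two-phase polynomial} is a triple $V=(g,p,q)$ of polynomials, where $g=g(X')$ has degree at most $k$, $g(0)=0$, and $p(X),q(X)$ have degree at most $k-1$. We let $|V|$ be the largest absolute value of its coefficients, and we always write
\[
d=x_n-g(X').
\]
The functions $pd$ and $qd$ are meant to approximate $u$ in $\Omega^+(u)$ and $\Omega^-(u)$. For $\beta\ge0$, the triple $V^\beta=(0,G(\beta),\beta)$ corresponds to the two-plane solution
\[
U_\beta=G(\beta)x_n^+-\beta x_n^-.
\]
The error of $V$ in the free boundary condition is
\[
\mathcal BV(X')=\big[\,p|\nabla d|-G(q|\nabla d|)\,\big](x',g(X'),t).
\]
We define a smooth map between finite dimensional spaces by
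\[
\mathcal T(V)=\big(T_{k-2}H(pd),\ T_{k-2}H(qd),\ T_{k-1}\mathcal BV\big).
\]
Given polynomials $P_\pm$ of degree at most $k-2$ (zero if $k=1$), let $\mathcal V_{P_\pm}$ be the class of those $V$ with $\mathcal T(V)=(P_+,P_-,0)$.

\begin{defn}
The solution $u$ is $(V,\eps)$ flat in $Q_r$ if, within $Q_r$,
\begin{gather*}
\{d>\eps\}\subset\Omega^+(u),\qquad \{d<-\eps\}\subset\Omega^-(u),\\
|u-pd|\le\eps\ \text{ in }\Omega^+(u),\qquad |u-qd|\le\eps\ \text{ in }\Omega^-(u).
\end{gather*}
\end{defn}

No sign is imposed on $q$, and the error in the negative phase is not weighted by the slope. Set
\[
V_r=\big(r^{-1}g(rx',r^2t),\ p(rx,r^2t),\ q(rx,r^2t)\big).
\]
Then $u$ is $(V,\eps)$ flat in $Q_r$ exactly when $u_{0,r}$ is $(V_r,\eps/r)$ flat in $Q_1$. Also, $\mathcal T(V)=\mathcal T(\bar V)$ exactly when $\mathcal T(V_r)=\mathcal T(\bar V_r)$.

The goal is to prove $(V,C\lambda^{k+\gamma})$ flatness in $Q_\lambda$ for all small $\lambda$. As in \cite{D,DFS1}, we linearize. With
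\begin{equation}\label{const}
\alpha=G(\beta),\qquad \sigma=\beta/\alpha\ge0,\qquad \kappa=G'(\beta)\ge0,
\end{equation}
the linearized problem at $U_\beta$ is
\[
Hw^\pm=0\ \text{ in }\{\pm x_n>0\},\qquad w^-=\sigma w^+,\quad \p_nw^+=\kappa\,\p_nw^-\ \text{ on }\{x_n=0\}.
\]
Its solutions have the form
\begin{equation}\label{evenodd}
w^+=w^e+\kappa w^o,\qquad w^-=\sigma w^e+w^o,
\end{equation}
where $w^e$ and $w^o$ are caloric, and respectively even and odd in $x_n$. This representation does not deteriorate as $\beta\to0$.

The difficulty is to prove convergence to this problem. Since $q$ may vanish or change sign, the translates of our profiles are not ordered, and the usual Harnack inequality for flat solutions does not apply. We slide only a surface until it touches the free boundary, and then estimate the two slopes at the contact point separately. An unbounded caloric function keeps the contact point away from the parabolic boundary. This identifies the half-relaxed limits (in the sense of Barles and Perthame \cite{BP}) of the normalized free boundaries, and uniform convergence follows.

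\section{Initial configurations}\label{initial}

Let $u$ be a solution with $|u|,|f_\pm|\le L$ which satisfies \eqref{flat}. By \eqref{kato} and Lemma \ref{barrier} in Appendix A, there is $L_1=C(n)L$ such that
\begin{equation}\label{growth}
|u|\le L_1(|x_n|+\eta)\quad\text{in }Q_{7/8}.
\end{equation}
From now on $L_1$ is fixed. We first show that $u$ is close to a two-plane solution at a smaller scale.

\begin{lem}\label{start}
For every $\eps>0$ there is $\tau>0$, depending on $\eps,n,L,G$, such that the following holds. If $r\le\tau$, $\eta\le\tau r$ and $X_0\in F(u)\cap Q_{3/4}$, then $u_{X_0,r}$ is $(V^\beta,\eps)$ flat in $Q_1$ for some $\beta\in[0,L_1]$.
\end{lem}

\begin{proof}
Consider any sequence of such rescalings $v_j$, with $\tau_j\to0$. They are solutions in $Q_{1/(8r_j)}$, their forcing terms tend to zero, and $0\in F(v_j)$. They satisfy \eqref{flat} and \eqref{growth} in these cylinders with $2\tau_j$ in place of $\eta$.

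By interior estimates, a subsequence converges locally uniformly in $\{t\le0\}$ to a function $v$ which is caloric in $\{x_n\ne0\}$ and satisfies $|v|\le L_1|x_n|$. Odd reflection and Liouville's theorem give $v=\alpha x_n^+-\beta x_n^-$ with $\alpha,\beta\in[0,L_1]$. It suffices to show that $\alpha=G(\beta)$.

Let
\[
D_j=x_n-\sqrt{\tau_j}\,(|x'|^2-t)-c_j,
\]
where $c_j\in[0,2\tau_j]$ is chosen so that the maximum of $D_j$ on $F(v_j)\cap\overline{Q_1}$ is zero. The maximum is attained at points $X_j\to0$, and $\{D_j>0\}\subset\Omega^+(v_j)$ in $Q_{1/2}$. In view of \eqref{kato}, Corollary \ref{slope} applies to $\alpha D_j-v_j$ in $\{D_j\ge0\}$ and to $v_j^--\beta|D_j|$ in $\{D_j\le0\}$. It gives
\[
v_j\ge(\alpha-o(1))D_j^+-(\beta+o(1))D_j^-\quad\text{in }Q_{1/4}.
\]
If $\alpha>0$, Definition \ref{visc} at $X_j$ yields $\alpha\le G(\beta)$. If $\alpha=0$ this inequality is trivial.

Next take $D_j=x_n+\sqrt{\tau_j}(|x'|^2-t)+c_j$, with minimum zero on $F(v_j)\cap\overline{Q_1}$. We apply the corollary to $v_j^+-\alpha D_j$ in $\{D_j\ge0\}$ and to $v_j+\beta|D_j|$ in $\{D_j\le0\}$. Since $v_j\le0$ in the latter set,
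\[
v_j\le(\alpha+o(1))D_j^+-(\beta-o(1))^+D_j^-\quad\text{in }Q_{1/4}.
\]
Hence $\alpha\ge G(\beta)$.
\end{proof}

The next lemma allows us to correct a polynomial so that it belongs to $\mathcal V_{P_\pm}$. With the notation \eqref{const}, the differential of $\mathcal T$ at $V^\beta$ is
\begin{equation}\label{diff}
(-\xi,a,b)\longmapsto\big(H(\alpha\xi+ax_n),\ H(\beta\xi+bx_n),\ (a-\kappa b)|_{x_n=0}\big).
\end{equation}

\begin{lem}\label{correct}
There are universal $c,C>0$ such that, if $\beta\in[0,L_1]$, $|V-V^\beta|\le c$ and $|R-\mathcal T(V)|\le c$, then $\mathcal T(\bar V)=R$ for some $\bar V$ with $|\bar V-V|\le C|R-\mathcal T(V)|$.
\end{lem}

\begin{proof}
By the inverse function theorem and the compactness of $[0,L_1]$, it is enough to show that \eqref{diff} is onto. For $\psi=\sum_i c_i(X')x_n^i$ we have
\[
H\psi=\sum_i\big(Hc_i-(i+2)(i+1)c_{i+2}\big)x_n^i .
\]
Thus we may prescribe $c_0=0$, any $c_1$ of degree at most $k-1$, and any $H\psi$ of degree at most $k-2$, and solve recursively for $\psi$ of degree at most $k$. Take $\xi=0$ and apply this to $\psi=ax_n$ and $\psi=bx_n$.
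\end{proof}

\section{The improvement of flatness}

The improvement rests on the following proposition, whose proof is given in the next section.

\begin{prop}[Linearization]\label{lin}
Let $u_j$ be solutions in $Q_1$, with forcing terms $f_{\pm,j}$, which are $(V_j,\eps_j)$ flat in $Q_1$. Assume that $\eps_j\to0$, $\|f_{\pm,j}\|_\infty\to0$, $V_j=(g_j,p_j,q_j)\to V^\beta$ with $\beta\in[0,L_1]$, and
\begin{equation}\label{errors}
|H(p_jd_j)-f_{+,j}|+|H(q_jd_j)-f_{-,j}|+|\mathcal BV_j|=o(\eps_j)
\end{equation}
uniformly in $Q_1$. On $\Omega^\pm(u_j)\cup F(u_j)$ define, respectively,
\[
w_j^+=\frac{u_j-p_jd_j}{\eps_j},\qquad w_j^-=\frac{u_j-q_jd_j}{\eps_j}.
\]
Then there are universally bounded caloric functions $w^e,w^o$ in $Q_{3/4}$, respectively even and odd in $x_n$, such that along a subsequence
\[
w_j^+-(w^e+\kappa w^o)\to0,\qquad w_j^--(\sigma w^e+w^o)\to0,
\]
uniformly on the intersections of their domains with $Q_{1/2}$.
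\end{prop}

\begin{prop}[Improvement of flatness]\label{improve}
There are universal $\rho,\bar\delta,\bar\lambda\in(0,1/4)$ and $C_0$ such that the following holds. Let $u$ be a solution in $Q_1$ with $0\in F(u)$ and $|f_\pm|\le1$. Let $\lambda\le\bar\lambda$, and assume that
\begin{equation}\label{fsmall}
\|f_\pm-P_\pm\|_{L^\infty(Q_\lambda)}\le\bar\delta\lambda^{k-2+\gamma}.
\end{equation}
Suppose that $u$ is $(V,\lambda^{k+\gamma})$ flat in $Q_\lambda$, where $V\in\mathcal V_{P_\pm}$ and $|V-V^\beta|\le\bar\delta$ for some $\beta\in[0,L_1]$. Then $u$ is $(\bar V,(\rho\lambda)^{k+\gamma})$ flat in $Q_{\rho\lambda}$ for some $\bar V\in\mathcal V_{P_\pm}$ with
\begin{equation}\label{increment}
|\bar V_\lambda-V_\lambda|\le C_0\lambda^{k-1+\gamma}.
\end{equation}
In particular, $|\bar V-V|\le C_0\lambda^\gamma$.
\end{prop}

\begin{proof}
The constants $C_0$ and $\rho$ are specified in Steps 2 and 3.

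\textbf{Step 1. Compactness.} Suppose that the statement fails along sequences $\delta_j,\lambda_j\to0$ and $\beta_j\to\beta$. For $V\in\mathcal V_{P_\pm}$ with bounded coefficients, Taylor's formula gives
\[
|H(pd)-P_+|+|H(qd)-P_-|\le C\lambda^{k-1},\qquad|\mathcal BV|\le C\lambda^k\quad\text{in }Q_\lambda .
\]
We rescale by $\lambda_j$ and call $u_j,V_j$ the rescaled solutions and polynomials. Then $u_j$ is $(V_j,\eps_j)$ flat in $Q_1$, with $\eps_j=\lambda_j^{k-1+\gamma}$. Moreover $V_j\to V^\beta$, the forcing terms are bounded by $\lambda_j$, and the left side of \eqref{errors} is at most $C\lambda_j^k+2\delta_j\eps_j=o(\eps_j)$. Let $w^e,w^o$ be given by Proposition \ref{lin}. Since $w_j^+(0)=0$, we have $w^e(0)=0$.

\textbf{Step 2. The new polynomial.} The polynomials $\psi^+=T_k(w^e+\kappa w^o)$ and $\psi^-=T_k(\sigma w^e+w^o)$ are caloric. Setting $\xi=\alpha^{-1}(T_kw^e)|_{x_n=0}$, we can write
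\[
\psi^+=\alpha\xi+ax_n,\qquad\psi^-=\beta\xi+bx_n,\qquad\text{with } a=\kappa b\ \text{ on }\{x_n=0\}.
\]
Thus $\Xi=(-\xi,a,b)$ lies in the kernel of \eqref{diff}. By interior estimates $|\Xi|\le C_0/2$ for a universal $C_0$. Since $\mathcal T$ is $C^1$ and $V_j\to V^\beta$,
\[
\mathcal T(V_j+\eps_j\Xi)=\mathcal T(V_j)+o(\eps_j).
\]
Lemma \ref{correct} provides $\bar V_j=V_j+\eps_j\Xi+o(\eps_j)$ with $\mathcal T(\bar V_j)=\mathcal T(V_j)$.

\textbf{Step 3. Contradiction.} Uniformly in $Q_1$,
\[
\bar p_j\bar d_j=p_jd_j+\eps_j\psi^++o(\eps_j),\qquad \bar q_j\bar d_j=q_jd_j+\eps_j\psi^-+o(\eps_j).
\]
Hence, within $Q_{2\rho}$, the quantities
\[
|u_j-\bar p_j\bar d_j|\ \text{ on }\Omega^+(u_j)\cup F(u_j),\qquad |u_j-\bar q_j\bar d_j|\ \text{ on }\Omega^-(u_j)
\]
are at most $\eps_j(C\rho^{k+1}+o(1))$, with $C$ universal. As $\bar p_j\to\alpha\ge G(0)$, a bound of the same form holds for $|\bar d_j|$ on $F(u_j)\cap Q_{2\rho}$. We choose $\rho$ so that $C\rho^{k+1}\le\rho^{k+\gamma}/2$.

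A point of $Q_\rho$ where $\pm\bar d_j>\eps_j\rho^{k+\gamma}$ is then joined to $\{\pm d_j>\eps_j\}$ by a short vertical segment which avoids $F(u_j)$. It therefore belongs to $\Omega^\pm(u_j)$. So $u_j$ is $(\bar V_j,\eps_j\rho^{k+\gamma})$ flat in $Q_\rho$ for large $j$. Scaling back gives a contradiction.
\end{proof}

\section{The linearization}

In this section we prove Proposition \ref{lin}. Let $\p_p$ denote the parabolic boundary, and write
\[
Q=Q_{3/4},\quad Q^\pm=Q\cap\{\pm x_n>0\},\quad Q'=Q\cap\{x_n=0\},\quad Z=\p_pQ\cap\{x_n=0\}.
\]
We identify $X'$ with $(x',0,t)$.

\medskip
\textbf{Step 1. Boundary values.} In $\Omega^\pm(u_j)$ we have $|w_j^\pm|\le1$ and $|Hw_j^\pm|=o(1)$. Along a subsequence, $w_j^\pm$ converges locally uniformly in $Q_1\cap\{\pm x_n>0\}$ to a caloric function $w^\pm$ with $|w^\pm|\le1$.

On $F(u_j)$ set $h_j=-d_j/\eps_j$. Then
\[
|h_j|\le1,\qquad w_j^+=p_jh_j,\qquad w_j^-=q_jh_j\qquad\text{on }F(u_j).
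\]
For large $j$, every vertical line through $Q'$ meets $F(u_j)$. For $Y\in Q'$ let $\underline h(Y)$ and $\overline h(Y)$ be the lower and upper limits of $h_j(X)$ as $j\to\infty$ and $F(u_j)\ni X\to Y$. We claim that, as $j\to\infty$ and $X\to Y$ in the domain of $w_j^\pm$,
\begin{equation}\label{bv}
\begin{aligned}
\alpha\underline h(Y)&\le\liminf w_j^+(X)\le\limsup w_j^+(X)\le\alpha\overline h(Y),\\
\beta\underline h(Y)&\le\liminf w_j^-(X)\le\limsup w_j^-(X)\le\beta\overline h(Y).
\end{aligned}
\end{equation}

Let $c<\alpha\underline h(Y)$. In a fixed neighborhood of $Y$ we have $w_j^+>c$ on $F(u_j)$ for large $j$. In this neighborhood let $z_j=(c-w_j^+)^+$ in $\Omega^+(u_j)$ and $z_j=0$ elsewhere. Then $z_j$ is continuous and uniformly bounded, $Hz_j\le1$, and $z_j=0$ on $\{d_j+\eps_j=0\}$. Lemma \ref{barrier} gives $z_j\le C(d_j+\eps_j)^+$ near $Y$. This proves the first inequality. The other three bounds are obtained in the same way.

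\medskip
\textbf{Step 2. The candidate limit.} Since $1+\kappa\sigma\ge1$, there is a unique pair of functions on $\p_pQ\setminus Z$, one even and one odd, for which \eqref{evenodd} holds on $\p_pQ\cap\{\pm x_n>0\}$. They are continuous and universally bounded. Let $w^e,w^o$ be their Poisson integrals in $Q$, and put
\[
\tilde w^+=w^e+\kappa w^o,\qquad\tilde w^-=\sigma w^e+w^o .
\]
These functions are caloric in all of $Q$, and $\tilde w^\pm$ takes the values $w^\pm$ continuously on $\p_pQ\cap\{\pm x_n>0\}$.

Let $S$ be the Poisson integral of $|x_n|^{-1/2}$ in $Q$. It is finite, because caloric measure in a cylinder has bounded density. Moreover $S$ is even in $x_n$, $S\ge1$, and $S\to+\infty$ at $Z$. Adding small multiples of $S$ shows that $Z$ can be ignored in the minimum principle for caloric functions in $Q^\pm$ which are bounded below.

We shall prove that
\begin{equation}\label{goal}
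\alpha\overline h\le w^e\le\alpha\underline h\quad\text{on }Q'.
\end{equation}

\medskip
\textbf{Step 3. The bound for $\underline h$.} Fix $\theta>0$ and define the caloric functions
\[
\psi^+=\tilde w^+-\theta(S-x_n),\qquad\psi^-=\tilde w^--\theta\sigma S .
\]
With $\xi=\alpha^{-1}(w^e-\theta S)|_{x_n=0}$, there are smooth functions $a,b$ in $Q$ such that
\begin{equation}\label{ab}
\psi^+=\alpha\xi+ax_n,\qquad\psi^-=\beta\xi+bx_n,\qquad a-\kappa b=\theta\ \text{ on }Q'.
\end{equation}
Suppose for contradiction that $m:=\sup_{Q'}(\xi-\underline h)>0$. By \eqref{bv} and the minimum principle,
\begin{equation}\label{order}
w^+\ge\psi^+-\alpha m\ \text{ in }Q^+,\qquad w^-\ge\psi^--\beta m\ \text{ in }Q^-.
\end{equation}

\emph{The contact point.} Let $m_j$ be the supremum of $\xi(X')-h_j(X)$ over all $X\in F(u_j)$ with $X'\in Q'$. The set $\{\xi\ge-2\}$ is a compact subset of $Q'$, and outside it $\xi-h_j<-1$. Hence, along a subsequence, $m_j\to m$ and $m_j$ is attained at points $X_j\to Y\in Q'$. The function
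\[
D_j=d_j+\eps_j(\xi-m_j)
\]
is nonpositive on the part of $F(u_j)$ over $Q'$, and it vanishes at $X_j$. Fix a relatively open neighborhood $\mathcal N$ of $Y$ with compact closure in $Q$. Moving along vertical segments, we find that $\{D_j>0\}\subset\Omega^+(u_j)$ in $\mathcal N$.

\emph{The two slopes.} Set
\[
\Phi_j^+=(p_j+\eps_ja)D_j,\qquad\Phi_j^-=(q_j+\eps_jb)D_j .
\]
By \eqref{ab}, in $C^2(\overline{\mathcal N})$,
\begin{equation}\label{Phi}
\frac{\Phi_j^+-p_jd_j}{\eps_j}\to\psi^+-\alpha m,\qquad\frac{\Phi_j^--q_jd_j}{\eps_j}\to\psi^--\beta m .
\end{equation}
Together with \eqref{errors}, this gives $H\Phi_j^\pm=f_{\pm,j}+o(\eps_j)$. In $\mathcal N$ consider
\[
z_j^+=\frac{\Phi_j^+-u_j}{\eps_j}\ \text{ on }\{D_j\ge0\},\qquad z_j^-=\frac{\Phi_j^-+u_j^-}{\eps_j}\ \text{ on }\{D_j\le0\}.
\]
Both are nonpositive on $\{D_j=0\}$. Both are uniformly bounded, by flatness and because $|D_j|\le C\eps_j$ on $\{D_j\le0\}\setminus\Omega^-(u_j)$. By \eqref{order} and \eqref{Phi}, they converge to nonpositive functions locally uniformly away from $\{x_n=0\}$. Also $Hz_j^+=o(1)$ in $\{D_j>0\}$.

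For $z_j^-$ we combine \eqref{kato} with the equation $Hu_j^-=-f_{-,j}$ in $\{d_j<-\eps_j\}$. We obtain
\[
Hu_j^-\le-f_{-,j}+2\|f_{-,j}\|_\infty\one_{\{d_j>-2\eps_j\}},
\]
and therefore
\begin{equation}\label{strip}
Hz_j^-\le o(1)\big(1+\eps_j^{-1}\one_{\{|D_j|<C\eps_j\}}\big)\quad\text{in }\{D_j<0\}.
\end{equation}
Corollary \ref{slope} now gives $z_j^\pm\le o(1)|D_j|$ near $Y$. By continuity, in a small cylinder $Q_{r_j}(X_j)$ we have $u_j\ge A_jD_j^+-B_jD_j^-$, with constants
\begin{equation}\label{AB}
A_j=p_j(X_j)+\eps_ja(Y)+o(\eps_j),\qquad B_j=q_j(X_j)+\eps_jb(Y)+o(\eps_j).
\end{equation}
Here $A_j>0$. Also $B_j\ge0$, since the bound for $z_j^-$ reads $0\le u_j^-\le B_j|D_j|$.

\emph{The free boundary condition.} Let $\hat X_j$ be the vertical projection of $X_j$ on $\{d_j=0\}$, and let $s_j=(q_j|\nabla d_j|)(\hat X_j)$, so that $s_j\to\beta$. We have $|X_j-\hat X_j|\le\eps_j$ and $\nabla p_j,\nabla q_j\to0$. Since $\nabla g_j\to0$ and $\p_n\xi=0$, we also have $|\nabla D_j|=|\nabla d_j|+o(\eps_j)$. Using $\mathcal BV_j=o(\eps_j)$, we find at $X_j$
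\begin{equation}\label{expand}
\begin{aligned}
A_j|\nabla D_j|&=G(s_j)+\eps_ja(Y)+o(\eps_j),\\
G(B_j|\nabla D_j|)&=G(s_j)+\eps_j\kappa b(Y)+o(\eps_j).
\end{aligned}
\end{equation}
Definition \ref{visc} gives $a(Y)\le\kappa b(Y)$, which contradicts \eqref{ab}. Thus $\xi\le\underline h$. Letting $\theta\to0$ proves the second inequality in \eqref{goal}.

\medskip
\textbf{Step 4. The bound for $\overline h$.} Replace $\theta$ by $-\theta$ in the definitions of $\psi^\pm,\xi,a,b$, and suppose that $m:=\sup_{Q'}(\overline h-\xi)>0$. Then $w^+\le\psi^++\alpha m$ and $w^-\le\psi^-+\beta m$. As before, we find $m_j\to m$ such that $D_j=d_j+\eps_j(\xi+m_j)$ is nonnegative on $F(u_j)$ over $Q'$ and vanishes at free boundary points $X_j\to Y\in Q'$. Now $\{D_j<0\}\subset\Omega^-(u_j)$ near $Y$.

Define $\Phi_j^\pm$ by the same formulas, and consider
\[
z_j^+=\frac{u_j^+-\Phi_j^+}{\eps_j}\ \text{ on }\{D_j\ge0\},\qquad z_j^-=\frac{u_j-\Phi_j^-}{\eps_j}\ \text{ on }\{D_j\le0\}.
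\]
This time $Hz_j^-=o(1)$, and $z_j^+$ satisfies the inequality \eqref{strip} in $\{D_j>0\}$. Corollary \ref{slope} applies again. Since $u_j\le0$ in $\{D_j\le0\}$, we obtain
\[
u_j\le A_jD_j^+-\max(B_j,0)D_j^-\quad\text{near }X_j,
\]
with constants of the form \eqref{AB}. Thus \eqref{expand} still holds.

The constant $B_j$ may be negative, and we must estimate its negative part. Fix $N\ge1$ and let $X$ be the point at distance $N\sqrt{\eps_j}$ vertically below $\hat X_j$. It lies in $\Omega^-(u_j)$, so
\[
0\ge u_j(X)\ge-q_j(X)N\sqrt{\eps_j}-\eps_j .
\]
Hence $q_j(\hat X_j)\ge-\sqrt{\eps_j}\,(N^{-1}+o(1)N)$. As $N$ is arbitrary, $\min(B_j,0)=o(\sqrt{\eps_j})$.

Since $G'(0)\ge0$, we have $G(s)\le G(0)+Cs^2$ for $-1\le s\le0$. Definition \ref{visc} therefore gives, at $X_j$,
\[
A_j|\nabla D_j|\ge G\big(\max(B_j,0)|\nabla D_j|\big)\ge G(B_j|\nabla D_j|)-o(\eps_j).
\]
By \eqref{expand}, $a(Y)\ge\kappa b(Y)$. This contradicts $a-\kappa b=-\theta$ on $Q'$, and \eqref{goal} follows.

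\medskip
\textbf{Step 5. Conclusion.} By \eqref{bv} and \eqref{goal}, $w_j^\pm(X)\to\tilde w^\pm(Y)$ as $j\to\infty$ and $X\to Y\in Q'$. In particular, $w^\pm$ and $\tilde w^\pm$ are bounded caloric functions in $Q^\pm$ with the same boundary values off $Z$. They therefore coincide. So the same convergence holds at every $Y\in Q^\pm\cup Q'$, and it is uniform on compact sets. \qed

\section{The iteration}\label{iteration}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\rho,\bar\delta,\bar\lambda,C_0$ be as in Proposition \ref{improve}. Fix $\lambda_0\le\bar\lambda$ so that $\lambda_i=\rho^i\lambda_0$ satisfies $C_0\sum_{i\ge0}\lambda_i^\gamma\le\bar\delta/2$.

Let $\eps>0$ be small, let $\tau$ be given by Lemma \ref{start}, and take $r=\min(\tau,\eps)$ and $\bar\eta\le\tau r$. For $X_0\in F(u)\cap Q_{3/4}$, the function $v=u_{X_0,r}$ is $(V^\beta,\eps)$ flat in $Q_1$. Let $P_\pm$ be the Taylor polynomials of degree $k-2$ of its forcing terms. Their coefficients are bounded by $C\eps$. Since $\mathcal T(V^\beta)=0$, Lemma \ref{correct} gives $V^{(0)}\in\mathcal V_{P_\pm}$ with $|V^{(0)}-V^\beta|\le C\eps$.

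We can therefore fix a universal $\eps$ so that:
\begin{itemize}
\item the forcing terms of $v$ are bounded by $1$ and satisfy \eqref{fsmall} for every $\lambda\le1$;
\item $|V^{(0)}-V^\beta|\le\bar\delta/2$, and $v$ is $(V^{(0)},\lambda_0^{k+\gamma})$ flat in $Q_{\lambda_0}$.
\end{itemize}
By the choice of $\lambda_0$, Proposition \ref{improve} can be applied indefinitely. It produces $V^{(i)}\in\mathcal V_{P_\pm}$, within distance $\bar\delta$ of $V^\beta$, such that $v$ is $(V^{(i)},\lambda_i^{k+\gamma})$ flat in $Q_{\lambda_i}$. Summing \eqref{increment} coefficient by coefficient, we find that $V^{(i)}$ converges to some $V^{(\infty)}\in\mathcal V_{P_\pm}$, with
\[
|V^{(\infty)}_{\lambda_i}-V^{(i)}_{\lambda_i}|\le C\lambda_i^{k-1+\gamma}.
\]
We now scale back by the universal factor $r$. For each $X_0\in F(u)\cap Q_{3/4}$ we obtain $V=(g,p,q)$, with $|V|\le C$ and $\mathcal BV(0)=0$, such that
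\begin{equation}\label{final}
u(X_0+\cdot)\ \text{ is }(V,C\lambda^{k+\gamma})\text{ flat in }Q_\lambda\quad\text{for all }\lambda\le r .
\end{equation}

Let $X\in Q_r$ with $X_0+X\in F(u)$. Then $|x_n-g(X')|\le C\|X\|^{k+\gamma}$ and $|x_n|\le2\bar\eta$. After decreasing $\bar\eta$, this implies $|x_n|\le C\|X'\|$. Thus $F(u)$ is a graph $x_n=\varphi(X')$ in $Q_{2/3}$, and
\[
|\varphi(X_0'+X')-\varphi(X_0')-g(X')|\le C\|X'\|^{k+\gamma}\quad\text{for small $X'$ with $t\le0$}.
\]
By Campanato's characterization of H\"older spaces, $\varphi\in C^{k,\gamma}$ with a universal bound. In the same way, \eqref{final} and the interior estimates for $Hu=f_\pm$ give the $C^{k,\gamma}$ bound for $u$ on each side. The identity $\mathcal BV(0)=0$ is the free boundary condition at $X_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
We use \eqref{final} with $k=1$ and $\gamma=1/2$. For $X_0\in F(u)\cap Q_{3/4}$ and small $s$, the functions $u_{X_0,s}$ are uniformly bounded in $Q_1$. After a spatial rotation they satisfy \eqref{flat} with $\eta=Cs^{1/2}$. Given any $k$, Theorem \ref{main} applies to them for some $s$ independent of $X_0$. The cylinders $Q_{s/2}(X_0)$ contain a relative neighborhood of each point of $F(u)\cap Q_{1/2}$, and the result follows.
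\end{proof}

\section{The singular limit}\label{singular}

In this section $G(b)=\sqrt{1+b^2}$ and $u$ is a limit solution. Such a function need not be a viscosity solution, as $c|x_n|$ shows. We use the method of Weiss \cite{We}, developed for nonnegative solutions, to verify the hypotheses of Corollary \ref{smooth} near the relevant points.

By Appendix B, $u$ is locally Lipschitz with respect to $\|\cdot\|$, subcaloric, and caloric in $\{u\ne0\}$. In particular $u^-$ is subcaloric, so $u=-u^-$ is caloric in $\Omega^-(u)$. We fix an order parameter $\chi$ as in Lemma \ref{compact}. It takes values in $\{0,1\}$, equals $1$ in $\{u>0\}$ and $0$ in $\{u<0\}$, and satisfies
\begin{equation}\label{domain}
\nabla(|\nabla u|^2+\chi)=2\operatorname{div}(\nabla u\otimes\nabla u)-2u_t\nabla u .
\end{equation}

Let $\Gamma=(4\pi|t|)^{-n/2}e^{-|x|^2/(4|t|)}$, and let $\zeta(x)$ be a cutoff with small support which equals $1$ near $0$. In coordinates centered at $X_0$, set
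\[
W(X_0,r)=\frac1{3r^2}\int_{-4r^2}^{-r^2}\int\Big(|\nabla u|^2+\chi+\frac{u^2}{2t}\Big)\zeta^2\,\Gamma\,dx\,dt .
\]
By Lemma \ref{monotone}, for small $r<R$ and locally uniformly in $X_0$,
\begin{equation}\label{mono}
W(X_0,R)-W(X_0,r)+CR^2\ge\iint_{\{-R^2<t<-4r^2\}}\frac{(u-x\cdot\nabla u-2tu_t)^2}{4t^2}\,\zeta^2\,\Gamma .
\end{equation}
Thus $\Theta(X_0)=\lim_{r\to0}W(X_0,r)$ exists in $[-\infty,\infty)$. It does not depend on $\zeta$. It is upper semicontinuous, because $W(\cdot,r)$ is continuous.

Let $u(X_0)=0$, and let $u_0$ be a blow-up at $X_0$. By Appendix B, it is a globally Lipschitz limit solution, and along a subsequence the rescaled gradients and order parameters converge strongly to $\nabla u_0$ and to an order parameter $\chi_0$. The rescaled energies then converge to the energy $W_0$ of $(u_0,\chi_0)$, defined with $\zeta\equiv1$. By lower semicontinuity, $W_0$ satisfies \eqref{mono} at every center with $C=0$. Since $W_0(0,\cdot)\equiv\Theta(X_0)$,
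\[
u_0(x,t)=\sqrt{-t}\;v\big(x/\sqrt{-t}\big)\quad\text{for }t<0 .
\]
The profile $v$ is Lipschitz and solves $\mathcal Lv+v/2=0$ in $\{v\ne0\}$. Here $\mathcal L=\Delta-\frac12y\cdot\nabla$, which is symmetric with respect to $d\mu=\Gamma(y,-1)\,dy$.

We use three facts about a Lipschitz function $w$ which solves $\mathcal Lw+w/2=0$ in $\{w\ne0\}$.
\begin{enumerate}
\item[(G1)] $\int|\nabla w|^2d\mu=\frac12\int w^2d\mu$. This follows by testing with $(\pm w-s)^+$ and letting $s\downarrow0$.
\item[(G2)] If $\int w\,d\mu=0$, then $w$ is linear. Indeed, (G1) is then the equality case of the Gaussian Poincar\'e inequality.
\item[(G3)] If $w^+\not\equiv0$, then $\mu(\{w>0\})\ge1/2$. Indeed, by (G1) the first Dirichlet eigenvalue of $-\mathcal L$ in $\{w>0\}$ is at most $1/2$. By Ehrhard's theorem \cite{E}, half-spaces minimize this eigenvalue among open sets of given measure. For half-spaces of measure less than $1/2$ it exceeds $1/2$.
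\end{enumerate}
By (G1), for every $r>0$,
\begin{equation}\label{density}
\Theta(X_0)=\frac1{3r^2}\int_{-4r^2}^{-r^2}\int\chi_0\,\Gamma\,dx\,dt\ \in\ \big[\mu(\{v>0\}),\,1\big].
\end{equation}

If $v\le0$, then $v\equiv0$ by the strong maximum principle, since $u_0$ is subcaloric and $u_0(0)=0$. If $v\equiv0$, then \eqref{domain} shows that $\chi_0=\chi_0(t)$ for $t<0$. Differentiating \eqref{density} then gives $4\chi_0(4t)-\chi_0(t)=3\Theta(X_0)$ for a.e.\ $t<0$, and the left side belongs to $\{-1,0,3,4\}$. In summary,
\begin{equation}\label{alt}
\text{either}\quad v^+\not\equiv0\ \text{ and }\ \Theta(X_0)\ge\tfrac12,\qquad\text{or}\quad v\equiv0\ \text{ and }\ \Theta(X_0)\in\{0,1\}.
\end{equation}

\begin{lem}\label{classify}
Assume that $v\not\equiv0$ and that one of the following holds:
\begin{enumerate}
\item $v$ changes sign;
\item $v\le0$ in $\{y_n<0\}$;
\item $v>0$ in $\{y_n>0\}$ and $\Theta(X_0)<1$.
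\end{enumerate}
Then, after a rotation in case (1), $u_0=U_\beta$ and $\chi_0=\one_{\{x_n>0\}}$ for $t<0$, with $\beta\ge0$. In particular $\Theta(X_0)=1/2$.
\end{lem}

\begin{proof}
We first show that $v=\alpha y_n^+-\beta y_n^-$ with $\alpha>0$ and $\beta\ge0$.

In case (1), apply (G2) to $v^+-cv^-$, with $c>0$ chosen so that the mean is zero.

In case (2), apply (G2) to the odd reflection of $v^+$. We get $v^+=\alpha y_n^+$, and $\alpha>0$ by \eqref{alt}. So $v=0$ on $\{y_n=0\}$, and (G2) applies also to the odd reflection of $v|_{\{y_n<0\}}$.

In case (3), we test the equation with $y_n^+$ and then integrate by parts:
\[
\frac12\int_{\{y_n>0\}}y_nv\,d\mu=\int_{\{y_n>0\}}\p_nv\,d\mu=\frac12\int_{\{y_n>0\}}y_nv\,d\mu-\int_{\{y_n=0\}}v\,\Gamma(y,-1)\,dy' .
\]
Thus $v=0$ on $\{y_n=0\}$, and $v$ is linear on each side by (G2). It is not positive on both sides, because $\Theta(X_0)<1$.

Finally, \eqref{domain} shows that $\chi_0-(\p_nu_0)^2$ does not depend on $x_n$ for $t<0$. Hence $\chi_0=1-\alpha^2+\beta^2$ in $\{x_n<0\}$. This number is zero: if $\beta>0$ because $u_0<0$ there, and if $\beta=0$ because it is less than $1$.
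\end{proof}

The next lemma is a two-phase counterpart of the analysis of points of density zero in \cite[Section 10]{We}.

\begin{lem}\label{half}
$\Theta\ge1/2$ on $F(u)$.
\end{lem}

\begin{proof}
Suppose that $0\in F(u)$ and $\Theta(0)<1/2$. By \eqref{mono}, there are $R>0$ and an open cylinder $\mathcal N$ centered at $0$ such that
\begin{equation}\label{less}
W(X,r)\le W(X,R)+CR^2<1/2\quad\text{for }X\in\mathcal N,\ r<R .
\end{equation}
By \eqref{alt}, $\sup_{Q_r(X)}|u|=o(r)$ at every zero $X\in\mathcal N$ of $u$.

We claim that if $X_1,X_2\in\mathcal N$, $t_1<t_2$ and $u(X_1)>0$, then $u(X_2)>0$. Take a thin closed oblique cylinder in $\mathcal N$ whose axis joins $X_1$ to $X_2$, with $u>0$ on its bottom. If the claim fails, $u$ has an earliest zero $X_3$ in this cylinder. Before that time $u$ is positive and caloric there. By the strong maximum principle $X_3$ lies on the lateral boundary, and by Hopf's lemma $u$ grows linearly away from $X_3$. This is impossible, and the claim follows.

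Since $u(0)=0$, the claim gives $u\le0$ in $\mathcal N\cap\{t\le0\}$. Since $0\in\p\{u>0\}$, it also gives $u>0$ in $\mathcal N\cap\{t>0\}$. So $u^+$ is caloric in $\mathcal N$, hence smooth, and it vanishes for $t\le0$. For $t>0$ near the origin we thus have $u=O(\|X\|^2)$, $\nabla u=O(\|X\|)$ and $\chi=1$. It follows that $W((0,4r^2),r)\to1$ as $r\to0$, which contradicts \eqref{less}.
\end{proof}

\begin{lem}\label{spine}
Let $u_0$ be a blow-up at $X_0\in F(u)$ along $r_j$. Let $X_j=X_0+(r_jy_j,r_j^2\tau_j)$, with $(y_j,\tau_j)\to Y=(y,\tau)$ and $\liminf\Theta(X_j)\ge\Theta(X_0)$. Then
\begin{equation}\label{inv}
y\cdot\nabla u_0=\tau\,\p_tu_0=0\quad\text{in }\{t<0\}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{mono} at $X_j$, we have $W_0(Y,r)\ge\Theta(X_0)$ for all $r$. Rescaling by $r$ and using the global Lipschitz bound, we see that $W_0(Y,r)-W_0(0,r)\to0$ as $r\to\infty$. By monotonicity $W_0(Y,\cdot)$ is constant, so $u_0$ is self-similar about $Y$ in $\{t<\tau\}$. For $t<0$ and $\lambda\to\infty$,
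\[
u_0(x+y,t+\tau)=\lambda^{-1}u_0(\lambda x+y,\lambda^2t+\tau)=u_0(x+y/\lambda,t+\tau/\lambda^2)\to u_0(x,t).
\]
By self-similarity about the origin, $u_0(x+\lambda y,t+\lambda^2\tau)=u_0(x,t)$ whenever $\lambda>0$ and $t<\min(0,-\lambda^2\tau)$. Differentiating at $\lambda=0$ gives $y\cdot\nabla u_0=0$. The same identity then gives $\tau\p_tu_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
(i) A regular point satisfies (a) if $u_\nu^->0$ there, and (b) otherwise. Conversely, assume (a) or (b). By \eqref{alt} and Lemma \ref{classify}, $\Theta(X_0)=1/2$. Moreover, after a rotation, some sequence $u_j=u_{X_0,r_j}$ has a limit with $u_0=U_\beta$ and $\chi_0=\one_{\{x_n>0\}}$ for $t<0$.

We first check Definition \ref{visc} in a neighborhood of $X_0$ where $\Theta<1$. Let $X_1\in F(u)$ lie in this neighborhood, and let $u_1$ be a blow-up at $X_1$. By Lemma \ref{half} and \eqref{alt}, its profile is not zero. Given a test function at $X_1$, we may normalize it and rotate so that $\nabla D(X_1)=e_n$.

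If it lies below $u$, then $u_1\ge Ax_n^+-Bx_n^-$ for $t<0$. Case (3) of Lemma \ref{classify} gives $u_1=U_{\beta_1}$ there, with $\beta_1\le B$. Hence $A\le G(\beta_1)\le G(B)$. If it lies above $u$, case (2) gives $A\ge G(\beta_1)\ge G(B)$. So $u$ is a viscosity solution near $X_0$, with $f_\pm=0$.

Next we check flatness, also for times later than $t_0$. Fix $\eta\in(0,1)$ and let $\mathcal C=B_2\times(-4,4)$. By Lemmas \ref{half} and \ref{spine}, every limit $(y,\tau)$ of points of $F(u_j)$ has $y_n=0$. Thus $F(u_j)\cap\mathcal C\subset\{|x_n|\le\eta\}$ for large $j$, and each of the connected sets $\mathcal C\cap\{\pm x_n>\eta\}$ lies in a single phase. The upper one lies in $\Omega^+(u_j)$, because $u_0(e_n,-1)>0$. The lower one lies in $\Omega^-(u_j)$, because otherwise the rescaled order parameter would equal $1$ in it, while $\chi_0=0$ in $\{x_n<0,\ t<0\}$.

Corollary \ref{smooth} now applies to $u_j$ in $Q_1((0,1/8))$. The origin is an interior point of $Q_{1/2}((0,1/8))$, so $X_0$ is regular.

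\smallskip
(ii) We use the standard dimension reduction argument (see \cite{Wh}). Let $\Sigma$ be the set of points of $F(u)$ at which both alternatives fail, and let $u_0$ be a blow-up at a point of $\Sigma$.

If $u_0$ depends on $t$ in $\{t<0\}$, the solutions $(y,\tau)$ of \eqref{inv} lie in $\R^n\times\{0\}$. Otherwise they form a subspace $\Pi\times\R$, and we claim that $\dim\Pi\le n-2$. If not, then $u_0=c_1x_n^++c_2x_n^-$ for $t<0$ after a rotation. If $c_1,c_2>0$, then $c_1=c_2$ by \eqref{domain}. In the remaining cases, either $c_1=c_2=0$, or the point is regular by Lemma \ref{classify} and (i). All of these are excluded, which proves the claim.

Thus, for $\rho<1$, the $\rho$-neighborhood of the solution set of \eqref{inv} in $\{\|Y\|\le1\}$ is covered by $C_n\rho^{-n}$ sets of parabolic diameter at most $\rho$. Given $s>n$, fix $\rho$ with $C_n\rho^{s-n}\le1/2$.

For integers $i,l\ge1$, let $\Sigma_{i,l}$ consist of the points $X\in\Sigma$ such that $l-1\le i\,\Theta(X)<l$ and such that, for every $r\le1/i$, the set
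\[
\{X_1\in F(u):\ \|X_1-X\|\le r,\ \Theta(X_1)\ge\Theta(X)-1/i\}
\]
can be covered by $C_n\rho^{-n}$ sets of diameter at most $\rho r$. Every $X\in\Sigma$ belongs to some $\Sigma_{i,l}$. Otherwise, a blow-up along radii $r_i\le1/i$ at which the covering fails would contradict Lemma \ref{spine}.

Any subset of $\Sigma_{i,l}$ of diameter at most $r\le1/i$ is covered by $C_n\rho^{-n}$ subsets of diameter at most $\rho r$. Iterating, we see that $\Sigma_{i,l}$ has zero $s$-dimensional parabolic Hausdorff measure. Hence so does $\Sigma$.
\end{proof}

\section{Appendix A}

We prove here the one-sided boundary estimate used above. It plays the role of the pointwise estimate in \cite[Appendix A]{DFS2}, and it allows a large right-hand side in a thin strip.

Let $\mathcal N$ be a relatively open subset of $\{t\le0\}$, and let $K\subset\mathcal N$ be compact. By reflection, both statements below also hold on the side $\{D\le0\}$, with $|D|$ in place of $D$.

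\begin{lem}\label{barrier}
Let $D=x_n-g(X')$, where $g\in C^2$ and $|\nabla g|,|g_t|,|Hg|\le1/2$. Let $M,\tau\ge0$ and $0<\eps\le1$. Suppose that $z$ is continuous in $\mathcal N\cap\{D\ge0\}$, that $z\le M$, that $z\le0$ on $\{D=0\}$, and that
\[
Hz\le\tau\big(1+\eps^{-1}\one_{\{D<\eps\}}\big)\quad\text{in }\{D>0\}
\]
in the sense of distributions. Then $z\le C(M+\tau)D$ in $K\cap\{D\ge0\}$, where $C=C(n,K,\mathcal N)$.
\end{lem}

\begin{proof}
Fix a small $r\le1/2$, depending on $K$ and $\mathcal N$. It suffices to consider points $X_0\in K$ with $0<D(X_0)<r$. The region
\[
\mathcal R=\{|x'-x_0'|<r,\ t_0-r^2<t\le t_0,\ 0<D<r\}
\]
then has its closure in $\mathcal N$. Set
\[
\phi_1=|x'-x_0'|^2+t_0-t+2n(2rD-D^2),\qquad\phi_2=\eps(1-e^{-D/\eps}).
\]
Since $|\nabla D|\ge1$ and $|HD|\le1/2$, in $\mathcal R$ we have
\[
H\phi_1\ge1-2n+3n\ge1,\qquad H\phi_2\ge\frac{e^{-D/\eps}}{2\eps}\ge\frac1{6\eps}\one_{\{D<\eps\}}.
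\]
Both functions are nonnegative, and $\phi_1\ge r^2$ on $\p_p\mathcal R\setminus\{D=0\}$. By the maximum principle, $z\le(M+\tau)r^{-2}\phi_1+6\tau\phi_2$ in $\mathcal R$. We evaluate at $X_0$ and use $\phi_2\le D$.
\end{proof}

\begin{cor}\label{slope}
Let $z_j$ and $D_j=x_n-g_j$ satisfy the hypotheses of Lemma \ref{barrier}, with $M$ fixed, $\tau_j\to0$, any $\eps_j\in(0,1]$, and $g_j\to0$ in $C^2$. Suppose that $\limsup z_j\le0$ uniformly on compact subsets of $\mathcal N\cap\{x_n>0\}$. Then $z_j\le o(1)D_j$ in $K\cap\{D_j\ge0\}$.
\end{cor}

\begin{proof}
Choose a relatively open $\mathcal N_1\supset K$ with compact closure in $\mathcal N$. The lemma gives $z_j\le CD_j$ in $\mathcal N_1$. Together with the hypothesis, this shows that $z_j\le M_j$ in $\mathcal N_1$, with $M_j\to0$. Now apply the lemma again in $\mathcal N_1$.
\end{proof}

\section{Appendix B}

We use the following results of \cite{C2} and \cite[Sections 2 and 3]{CLW1}. A locally bounded sequence of solutions of \eqref{sp}, with $\eps\to0$, is locally uniformly Lipschitz with respect to $\|\cdot\|$, and $\p_tu^\eps$ is bounded in $L^2_{loc}$. If $u^\eps\to u$ locally uniformly, then $\nabla u^\eps\to\nabla u$ in $L^2_{loc}$. The limit is subcaloric, and it is caloric in $\{u\ne0\}$.

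The next two lemmas are due to Weiss \cite{We} for nonnegative solutions. We include the proofs to show that the sign plays no role. Set $\chi^\eps=2\int_0^{u^\eps}\omega_\eps\in[0,1]$.

\begin{lem}\label{compact}
Along a subsequence, $\chi^\eps\to\chi$ in $L^1_{loc}$. The limit takes values in $\{0,1\}$, equals $1$ in $\{u>0\}$ and $0$ in $\{u<0\}$, and satisfies \eqref{domain}.
\end{lem}

\begin{proof}
Testing \eqref{sp} with a cutoff shows that $\omega_\eps(u^\eps)$ is bounded in $L^1_{loc}$. Hence so is $\nabla\chi^\eps=2\omega_\eps(u^\eps)\nabla u^\eps$. If $\phi_h$ is a spatial mollifier, then $\chi^\eps-\chi^\eps*\phi_h=O(h)$ in $L^1_{loc}$, uniformly in $\eps$. The identity
\[
\p_t(|\nabla u^\eps|^2+\chi^\eps)=2\operatorname{div}(u^\eps_t\nabla u^\eps)-2(u_t^\eps)^2
\]
shows that $(|\nabla u^\eps|^2+\chi^\eps)*\phi_h$ is bounded in $W^{1,1}_{loc}$ for fixed $h$. Since $|\nabla u^\eps|^2$ converges in $L^1_{loc}$, the sequence $\chi^\eps$ is precompact.

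On $\{\delta<\chi^\eps<1-\delta\}$ we have $\omega_\eps(u^\eps)\ge c_\delta/\eps$. So the measure of this set tends to zero locally, and $\chi\in\{0,1\}$. The values of $\chi$ in $\{u\ne0\}$ follow from uniform convergence. Finally, multiplying \eqref{sp} by $2\nabla u^\eps$ gives \eqref{domain} for $(u^\eps,\chi^\eps)$, and we pass to the limit.
\end{proof}

These compactness statements also apply to blow-up sequences. Indeed, $(u^\eps)_{X_0,r_j}$ solves \eqref{sp} with parameter $\eps/r_j$. Choose $\eps=\eps_j$ so small that $\eps_j/r_j\to0$ and that the rescalings of $u^\eps-u$, $\nabla u^\eps-\nabla u$ and $\chi^\eps-\chi$ tend to zero in $L^\infty_{loc}$, $L^2_{loc}$ and $L^1_{loc}$ respectively. Applying the results above to this diagonal sequence gives the properties of $(u_0,\chi_0)$ used in Section \ref{singular}.

\begin{lem}\label{monotone}
The inequality \eqref{mono} holds.
\end{lem}

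\begin{proof}
Let $y=x/\sqrt{-t}$, $s=-\log(-t)$, $v(y,s)=u^\eps(x,t)/\sqrt{-t}$ and $\eps'=\eps e^{s/2}$. Then
\[
v_s=\mathcal Lv+\frac v2-\omega_{\eps'}(v),\qquad \p_s\chi^\eps=(2v_s-v)\,\omega_{\eps'}(v).
\]
The inner integral in the definition of $W$, computed for $(u^\eps,\chi^\eps)$, is
\[
I=\int\mathcal E\,\zeta^2d\mu,\qquad \mathcal E=|\nabla v|^2+\chi^\eps-\frac{v^2}2,\qquad\zeta=\zeta(e^{-s/2}y).
\]
Integration by parts gives
\[
\frac{dI}{ds}=-\int\big(2v_s^2+v\,\omega_{\eps'}(v)\big)\zeta^2d\mu-4\int v_s\zeta\,\nabla v\cdot\nabla\zeta\,d\mu+\int\mathcal E\,\p_s(\zeta^2)\,d\mu .
\]
We have $v\,\omega_{\eps'}(v)\ge0$, $|\nabla v|\le C$ and $|\mathcal E|\le Ce^s$. The derivatives of $\zeta$ are supported in $\{|y|\ge ce^{s/2}\}$. By Young's inequality,
\[
\frac{dI}{ds}\le-\int v_s^2\zeta^2d\mu+Ce^{-s}.
\]
In the original variables this reads
\[
\frac{dI}{dt}\le-\int\frac{(u^\eps-x\cdot\nabla u^\eps-2tu^\eps_t)^2}{4t^2}\,\zeta^2\,\Gamma\,dx+C .
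\]
We integrate from $-R^2\ell$ to $-r^2\ell$, average over $\ell\in(1,4)$, and let $\eps\to0$. The energies converge by Lemma \ref{compact}, and the right side of \eqref{mono} is weakly lower semicontinuous.
\end{proof}

\end{document}
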